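\documentclass[12pt,reqno]{amsart}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amssymb,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{notn}[thm]{Notation}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\sT}{\mathsf T}
\newcommand{\ls}{\lesssim}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Global well-posedness down to scaling for NLS]{Global well-posedness and scattering down to the scaling threshold for intercritical defocusing nonlinear Schr\"odinger equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the defocusing nonlinear Schr\"odinger equation on $\R^d$ with an odd power $p$ which is mass-supercritical and energy-subcritical. We prove that every datum in $H^s(\R^d)$, with $s$ above the scaling exponent, generates a global solution which scatters. No symmetry or smallness is assumed. The result covers all odd $p\ge7$ on $\R$, all odd $p\ge5$ on $\R^2$, and the cubic equation on $\R^3$ for every $s>\frac12$. The proof combines an interaction estimate between a high frequency wave and the energy density of the low frequencies with an induction on the frequency. In dimension one the low frequencies act as a long range potential, and we also use a normal form correction of the mass density.
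\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper is about the defocusing equation
\begin{equation}\label{NLS}\tag{NLS}
\begin{cases}
i\p_tu+\Delta u=|u|^{p-1}u,\qquad (t,x)\in\R\times\R^d,\\
u|_{t=0}=u_0\in H^s(\R^d),
\end{cases}
\end{equation}
where $p$ is an odd integer. The scaling $u\mapsto \ell^{-\frac2{p-1}}u(t/\ell^2,x/\ell)$ preserves the equation and the $\dot H^{s_c}$-norm, with
\[
s_c:=\frac d2-\frac2{p-1}.
\]
We assume throughout that $0<s_c<1$. This leaves three families:
\begin{equation}\label{cases}
d=1,\ p\ge7;\qquad\qquad d=2,\ p\ge5;\qquad\qquad d=3,\ p=3.
\end{equation}

\noindent\textbf{Well-posedness for NLS:} The equation is locally well-posed in $H^s$ for $s\ge s_c$ \cite{CW}, and ill-posed below $s_c$ \cite{CCT}. Its flow conserves the mass $\|u\|_{L^2}^2$ and the energy
\[
E(u):=\int|\nabla u|^2+\frac2{p+1}|u|^{p+1}\,dx.
\]
For $s\ge1$, solutions are global and scatter \cite{GV,Nak}. For $s_c<s<1$, the energy may be infinite and the mass is too weak to iterate the local theory.

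The model case is the cubic equation on $\R^3$, where $s_c=\frac12$. Bourgain \cite{Bou} proved global existence for $s>\frac{11}{13}$. The $I$-method and the interaction Morawetz inequality gave global existence and scattering for $s>\frac45$ \cite{CKSTT}. This was lowered to $s>\frac57$ by Dodson \cite{Dod13} and to $s>\frac23$ by Su \cite{Su}. Kenig and Merle \cite{KM} proved scattering under the assumption that the $\dot H^{1/2}$-norm stays bounded. On $\R$ and $\R^2$, the results of \cite{CHVZ,CGT} hold above thresholds strictly larger than $s_c$. For \emph{radial} data in dimensions two and three, Dodson \cite{Dod19} reached the whole range $s>s_c$.

The same gap between the local and the global theory limits the study of random data. Knezevitch \cite{Kn1} proves that the Gaussian measures $\mu_s$ are quasi-invariant for the quintic equation on the circle when $s>\frac9{10}$. This is exactly the condition under which their samples fall within the global theory of \cite{LWX}, and he points out that going lower requires a global flow at lower regularity. In \cite{Kn2} he treats all odd powers, using quasi-invariance as a substitute for the missing deterministic theory. For the quintic power the mass is scale invariant, and the gap is closed on the line \cite{Dod16} and has been narrowed on the circle \cite{Dod26,SY}. For higher powers no conserved quantity lies at the scaling level. To the best of our knowledge, the gap had not been closed for general data in any of the cases \eqref{cases}.\\

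\noindent\textbf{Statement of the result:} We close it in all of them. Let $q:=\frac{(d+2)(p-1)}2$ be the exponent for which the $L^q_{t,x}$-norm is scale invariant.

\begin{thm}\label{main}
Let $(d,p)$ be as in \eqref{cases} and let $s>s_c$. For every $u_0\in H^s(\R^d)$, the solution of \eqref{NLS} is global and satisfies
\[
\|u\|_{L^q(\R\times\R^d)}\le C(1+\|u_0\|_{H^s})^{C},\qquad \sup_{t\in\R}\|u(t)\|_{H^s}<\infty,
\]
where $C=C(d,p,s)$. Moreover, there exist $u_\pm\in H^s(\R^d)$ such that
\[
\|u(t)-e^{it\Delta}u_\pm\|_{H^s}\longrightarrow0\qquad\text{as }t\to\pm\infty.
\]
\end{thm}

\noindent\textbf{Overview of the proof and comments:} As in the $I$-method, we rescale so that the truncated energies $E(P_{\le N}u)$ are of size $\eps^2N^{2-2s}$, and we prove that they are almost conserved. The price of the rescaling is a mass of size $\eps^{-A}$, where $A\to\infty$ as $s\to s_c$. The Morawetz inequality then splits the time axis into $\eps^{-B}$ intervals on which the solution is perturbative, with $B$ large. Adding up the errors over these intervals is what produces a threshold above $s_c$. We avoid this summation through two observations.

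-- \emph{A fast wave crosses the low frequency energy only once.} The energy density of $P_{\le\kappa}u$ satisfies a local conservation law with speed $O(\kappa)$, however nonlinear the low frequencies are. We pair it with the momentum density of a wave of frequency $N\gg\kappa$. The resulting estimate involves the small energy of the low frequencies instead of their large mass. In dimensions two and three, the Sobolev inequality on hyperplanes converts it into a bound on the potential $|P_{\le\kappa}u|^{p-1}$ seen by the wave.

-- \emph{The number of intervals decreases with the frequency.} The conservation laws of the truncated solution have source terms, and these involve two factors of frequency $\gtrsim\kappa$. Hence a weak space-time bound at frequencies $\ge\lambda$ implies a bound at frequencies $\ge K\lambda$ which is better by a power of $\eps$. Many intervals can then be merged into one. After a number of steps depending only on $B$, a single interval remains.

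In dimension one the potential $|u|^{p-1}$ is not dominated by the energy density, and the source terms cannot be estimated in absolute value. After a normal form correction of the mass density, their symbols vanish on the dangerous interactions. This produces a derivative in the right place.

Several ingredients come from earlier work. Interaction functionals with planar weights are due to Planchon and Vega \cite{PV}; see also \cite{CKSTT,CGT}. Dodson used them, with the mass density of the low frequencies, in the mass-critical problem \cite{Dod16}. Our induction is modelled on his long time Strichartz estimates, and the hyperplane inequality plays the role of the radial Sobolev inequality in \cite{Dod19}. Corrected densities and the division of symbols follow the approach of Ifrim and Tataru \cite{IT}.\\

\noindent\textbf{Further remarks:} -- We do not reach the endpoint $s=s_c$. The induction needs the mass to be bounded by a power of $1/\eps$, and this uses $s>s_c$.

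-- The argument is Euclidean. On a torus, a wave of frequency $N$ meets the low frequencies about $N$ times per unit time. The periodic analogue of Theorem~\ref{main} is not proved here, and we do not improve the range of quasi-invariance in \cite{Kn1,Kn2}.\\

\noindent\textbf{Organization of the paper:} Section~\ref{s2} contains notations and the local conservation laws. In Section~\ref{s3} we state the key estimate, Proposition~\ref{key}, and in Section~\ref{s4} we deduce the a priori bound behind Theorem~\ref{main}. Section~\ref{s5} describes the source terms and proves the interaction estimate. Proposition~\ref{key} is proved in Section~\ref{s6} for $d=2,3$ and in Section~\ref{s7} for $d=1$. Appendix~\ref{app} passes from smooth to rough data.

\section{Preliminaries}\label{s2}

\subsection{Notations}
We set $F(u):=|u|^{p-1}u$ and $f^h(x):=f(x+h)$, and we write $x=(x_1,x')$. The letters $N,M,\kappa,\lambda$ denote dyadic numbers. We fix a real radial $\chi\in C_c^\infty(\R^d)$, equal to $1$ for $|\xi|\le1$ and to $0$ for $|\xi|\ge2$. With $\psi(\xi):=\chi(\xi)-\chi(2\xi)$, we set
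\[
u_{\le N}=P_{\le N}u:=\chi(D/N)u,\qquad u_N=P_Nu:=\psi(D/N)u,\qquad \Pi_N:=\chi(8pD/N).
\]
For a time interval $J$, we abbreviate $L^r(J\times\R^d)$ to $L^r(J)$. A solution is \emph{smooth} if it belongs to $C^1(\R;H^k)$ for every $k$. Implicit constants depend only on $d,p,s$, unless indicated otherwise.

\begin{notn}\label{avg}
An \emph{average} of $f$ is a function $\int f^h\,d\nu(h)$, where $\nu$ is a complex measure of total variation $O(1)$. For example, if $M\le N$, then $u_M$ and $u_{\le M}$ are averages of $u_{\le N}$, and $N^{-1}\p_1u_N$ is an average of $u_N$.

Every bound for an integral $\int_J\int|f_1|^{a_1}\cdots|f_r|^{a_r}$ is meant to hold \emph{uniformly when each $f_j$ is translated in $x$}. By the inequalities of Jensen and H\"older, such a bound persists when $|f_j|^{a_j}$ is replaced by a product of $a_j$ moduli of averages of $f_j$.
\end{notn}

We fix an even function $\omega$ on $\R$ such that
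\[
\textstyle\int\omega=1,\qquad \omega(z)\sim\langle z\rangle^{-2},\qquad|\omega''|\ls\omega,\qquad\operatorname{supp}\widehat\omega\subset[-\frac1{16p},\frac1{16p}].
\]
It suffices to convolve $\langle z\rangle^{-2}$ with the square of a real even band-limited Schwartz function. Let $\omega_\kappa(z):=\kappa\omega(\kappa z)$. If $f$ has spectrum in $\{|\xi|\le2\kappa\}$ and $r\ge1$, Jensen's inequality gives
\begin{equation}\label{w1}
|f(x)|^r\ls_r\int\omega_\kappa(x_1-y_1)|f(y_1,x')|^r\,dy_1 .
\end{equation}
Since $\omega_\kappa(z+h)\ls\langle\kappa h\rangle^2\omega_\kappa(z)$, we also have, for a fixed $\tau\in C_c^\infty$ and $N\ge\kappa$,
\begin{equation}\label{w2}
\int\omega_\kappa(x_1-y_1)|\tau(D/N)f(x)|^2dx\ls\int\omega_\kappa(x_1-y_1)|f(x)|^2dx.
\end{equation}

\subsection{Local conservation laws}
The identities below hold up to divergences in $x'$. These play no role, because we only test against functions of $x_1$.

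If $i\p_tw+\Delta w=H$, we set $\rho:=|w|^2$, $j:=2\Im(\bar w\p_1w)$ and $\sT:=4|\p_1w|^2-\p_1^2\rho$. Then
\begin{equation}\label{massmom}
\begin{aligned}
\p_t\rho+\p_1j&=S^\rho:=2\Im(\bar wH),\\
\p_tj+\p_1\sT&=S^j:=2\Re(\bar H\p_1w-\bar w\p_1H).
\end{aligned}
\end{equation}
If $i\p_tv+\Delta v=F(v)+R$ and $\theta\in[0,1]$, then $\p_te+\p_1f=S^e$, where
\begin{equation}\label{energy}
\begin{aligned}
e&:=|\nabla v|^2+\tfrac2{p+1}|v|^{p+1}+\theta^2|v|^2,\\
f&:=2\Im\big(\p_1\bar v\,(\Delta v-F(v))+\theta^2\bar v\p_1v\big),\\
S^e&:=2\Im\big(\nabla\bar v\cdot\nabla R+\overline{F(v)}R+\theta^2\bar vR\big).
\end{aligned}
\end{equation}
Finally, suppose that $\p_t\alpha+\p_1\alpha^\flat=S_\alpha$ and $\p_t\beta+\p_1\beta^\flat=S_\beta$. For $a$ bounded and nondecreasing, an integration by parts gives
\begin{multline}\label{inter}
\frac d{dt}\iint a(x_1-y_1)\alpha(x)\beta(y)=\iint a'(x_1-y_1)\big[\alpha^\flat(x)\beta(y)-\alpha(x)\beta^\flat(y)\big]\\
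+\iint a(x_1-y_1)\big[S_\alpha(x)\beta(y)+\alpha(x)S_\beta(y)\big].
\end{multline}
We allow $a=\mathbf 1_{(0,\infty)}$, in which case $a'$ is the Dirac mass.

\subsection{The interaction Morawetz inequality}
The next lemma is a version, with a forcing term, of the inequalities in \cite{CKSTT,CGT,PV}.

\begin{lem}\label{mor}
Let $w$ be smooth, with spectrum in $\{|\xi|\le2N\}$. Suppose that on $J$ we have $\|w(t)\|_{L^2}\le m$ and $i\p_tw+\Delta w=\mu F(w)+H$, with $\mu\in\{0,1\}$. Then
\[
\|w\|_{L^{p+1}(J)}^{p+1}\ls(N^{s_c}m)^{p-1}(m^2+\Sigma),
\]
where $\Sigma:=\|wH\|_{L^1(J)}+N^{-1}\|H\nabla w\|_{L^1(J)}+N^{-1}\|w\nabla H\|_{L^1(J)}$.
\end{lem}

\begin{proof}
The term $\mu F(w)$ does not contribute to $S^\rho$, and it adds the nonnegative quantity $2\mu\frac{p-1}{p+1}|w|^{p+1}$ to $\sT$. We apply \eqref{inter} with $a=\mathbf 1_{(0,\infty)}$, $\alpha=j$ and $\beta=\rho$. Denote by $[\cdot]$ the integral in $x'$. The first term on the right of \eqref{inter} is at least
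\[
\int\Big(4[|\p_1w|^2][\rho]-[j]^2+(\p_1[\rho])^2\Big)dx_1\ge\int(\p_1[\rho])^2dx_1,
\]
by the Cauchy--Schwarz inequality. The functional is $O(Nm^4)$ and the sources contribute $O(Nm^2\Sigma)$. We average over the direction of the first axis and use polar coordinates in Fourier space. This gives
\[
\big\||\nabla|^{\frac{3-d}2}\rho\big\|_{L^2(J)}^2\ls Nm^2(m^2+\Sigma).
\]
For $d=3$ this is the claim. For $d=2$ we use $\|\rho\|_{L^3}^3\ls\|\nabla\rho\|_{L^2}^2\|\rho\|_{L^1}\ls N\||\nabla|^{1/2}\rho\|_{L^2}^2\|\rho\|_{L^1}$. For $d=1$ we use
\begin{equation}\label{GN}
\|\rho\|_{L^4}^4\ls\|\p_x\rho\|_{L^2}^2\|\rho\|_{L^1}^2 .
\end{equation}
In both cases the remaining powers of $w$ are bounded by $\|w\|_{L^\infty}\ls N^{d/2}m$.
\end{proof}

\section{Truncated energies and the key estimate}\label{s3}

Until the appendix, we fix $s\in(s_c,1)$ and a smooth solution $u$. We set $A:=2+\frac{(p+5)s_c}{s-s_c}$. For $\eps>0$ small and $N\ge1$, let
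\[
m_N:=\eps N^{-s},\qquad E_N:=N^2m_N^2,\qquad \eps_N:=N^{s_c}m_N\le\eps.
\]
We work on compact intervals $J$ on which
\begin{equation}\label{H}\tag{H}
\|u(t)\|_{L^2}^2\le\eps^{-A}\qquad\text{and}\qquad E(u_{\le N}(t))\le E_N\quad\text{for all }N\ge1.
\end{equation}
Under \eqref{H}, Bernstein's inequality gives, for $N\ge1$,
\begin{equation}\label{bern}
\|u_N\|_{L^2}\ls m_N,\qquad\|u_N\|_{L^\infty}\ls\eps_NN^{\frac2{p-1}},\qquad\|u_{\le N}\|_{L^\infty}^{p-1}\ls\eps^{2\frac{p-1}{p+1}}N^2.
\end{equation}
The last bound follows by summing the second one and using $\|u_{\le1}\|_{L^\infty}\ls\|u_{\le1}\|_{L^{p+1}}$.

We denote by $e_\kappa$ the density \eqref{energy} of $v=u_{\le\kappa}$, with $\theta=0$ if $d\le2$ and $\theta^2=\eps^{A+2}$ if $d=3$. In all cases $\int e_\kappa\le2E_\kappa$ for $\kappa\ge1$.

We use the following dyadic constants. First, $C_0\ge32p^2$ and $C_1:=64C_0$. Next, $L\ge8C_0$ is large enough for Lemma~\ref{onepass} below. Finally, $K:=2^{10}C_0L$.

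\begin{defn}\label{Z}
Let $\lambda\ge1$. For $d=2,3$, we set
\[
Z_\lambda(J):=\sup_{N\ge\lambda}\frac{Q_N(J)}{\eps m_N^2},\qquad Q_N(J):=\sup_h\int_J\int|u_N^h|^2|u_{\le N}|^{p-1}.
\]
For $d=1$, we set
\[
Z_\lambda(J):=\sup_{\substack{N,N'\ge\lambda\\ h\in\R}}\frac{\|\p_x(u_N\overline{u_{N'}^h})\|_{L^2(J)}^2}{(N+N')m_N^2m_{N'}^2}
+\sup_{\substack{N\ge L\lambda\\ h\in\R}}\frac N{m_N^2E_\lambda}\int_J\int|u_N^h|^2e_\lambda .
\]
\end{defn}

The quantity $Z_\lambda(J)$ is monotone and subadditive in $J$. Since $u$ is smooth, it is locally bounded by a constant (depending on $u$, $\eps$ and $\lambda$) times $|J|$. Hence $t\mapsto Z_\lambda([t_0,t])$ is continuous and vanishes at $t=t_0$.

\begin{prop}[Key estimate]\label{key}
There exists $C=C(d,p,s)$ such that the following holds for $\eps$ small enough. Let $\lambda\ge1$, and suppose that \eqref{H} holds on $J$ and that $Z_\lambda(J)\le\eps^{-1/2}$. Then:
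\begin{enumerate}
\item[(i)] $Z_{K\lambda}(J)\le C$.
\item[(ii)] If $\lambda=1$ and $\|u_{\le K^2}\|_{L^{p+1}(J)}^{p+1}\le\eps^4$, then $Z_1(J)\le C$.
\item[(iii)] For $N\ge K\lambda$ and $t,t'\in J$, we have $|E(u_{\le N}(t))-E(u_{\le N}(t'))|\le C\eps^{1/2}E_N$.
\item[(iv)] For $N\ge K\lambda$, we have $\|u_N\|_{L^{p+1}(J)}^{p+1}\le C\eps_N^{p-1}m_N^2$.
\end{enumerate}
\end{prop}

No assumption is made on the length of $J$. We postpone the proof to Sections~\ref{s6} and~\ref{s7}.

\section{Proof of the a priori bound}\label{s4}

Theorem~\ref{main} follows from the next statement by the standard arguments of Appendix~\ref{app}.

\begin{prop}\label{apriori}
Let $s\in(s_c,1)$ and $R_0\ge1$. Every smooth solution with $\|u_0\|_{H^s}\le R_0$ satisfies $\|u\|_{L^q(\R\times\R^d)}\le CR_0^C$, where $C=C(d,p,s)$.
\end{prop}

\begin{proof}[Proof of Proposition~\ref{apriori} assuming Proposition~\ref{key}]
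Set $B:=\frac12A(p+1)^2+1$. Fix an integer $k\ge4(B+5)+1$ and let $\Lambda:=K^k$. We take $\eps:=\eps_0/R_0$, where $\eps_0$ is small in terms of $d,p,s$ and $k$.

\underline{Step 1: scaling.} We replace $u$ by its rescaled version with parameter $\ell$, which does not change the $L^q$-norm. The inequality $\|f\|_{L^{p+1}}^{p+1}\ls\|f\|_{\dot H^{s_c}}^{p-1}\|\nabla f\|_{L^2}^2$ shows that the new datum satisfies
\[
\|u(0)\|_{L^2}^2\le\ell^{2s_c}R_0^2,\qquad E(u_{\le N}(0))\le C_*R_0^{p+1}\ell^{-2(s-s_c)}N^{2-2s}.
\]
We choose $\ell$ so that $C_*R_0^{p+1}\ell^{-2(s-s_c)}=\eps^3$. Then $\ell^{2(s-s_c)}\le\eps^{-p-5}$. Therefore the conserved mass is at most $\eps^{-A}$, and
\begin{equation}\label{init}
E(u_{\le N}(0))\le\eps E_N\qquad\text{for all }N\ge1.
\end{equation}

We now make a bootstrap assumption on $J=[0,T]$:
\begin{equation}\label{boot}
\eqref{H}\text{ holds on }J,\qquad Z_\Lambda(J)\le\eps^{-1/2}.
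\end{equation}
The function $t\mapsto\sup_{N\ge1}E(u_{\le N}(t))/E_N$ is continuous, since $u\in C(\R;H^1)$. So \eqref{boot} holds for small $T$. It will hold for every $T$ once we have improved the energy bound in \eqref{H} and the bound on $Z_\Lambda$.

\underline{Step 2: a polynomial space-time bound.} Let $X:=\|u\|_{L^{p+1}(J)}$, which is finite. Summing (iv) over $N>K\Lambda$ gives
\[
\|u-u_{\le K\Lambda}\|_{L^{p+1}(J)}\le1.
\]
Let $N_1:=C_0K\Lambda$ and $v:=u_{\le N_1}$. Then $i\p_tv+\Delta v=F(v)+R$, with
\[
R=P_{\le N_1}\big(F(u)-F(u_{\le K\Lambda})\big)-\big(F(v)-F(u_{\le K\Lambda})\big).
\]
Here $v-u_{\le K\Lambda}=P_{\le N_1}(u-u_{\le K\Lambda})$. By the inequalities of H\"older and Bernstein, $R$ and $N_1^{-1}\nabla R$ have norm $\ls X^{p-1}$ in $L^{\frac{p+1}p}(J)$. Lemma~\ref{mor} with $m=\eps^{-A/2}$ yields
\[
X^{p+1}\ls_k\eps^{-\frac{A(p+1)}2}(1+X^p).
\]
Hence $X^{p+1}\le\eps^{-B}$. The important point is that $B$ does not depend on $k$.

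\underline{Step 3: merging the intervals.} Let $g:=\lceil\eps^{-1/4}\rceil$. By Step 2, we can split $J$ into at most $\eps^{-B-5}\le g^{k-1}$ consecutive intervals $J'$ on which $\|u_{\le K^2}\|_{L^{p+1}(J')}^{p+1}\le\eps^4$. On each of them, (ii) and the continuity of $Z_1$ give $Z_1(J')\le C$.

We claim that, for $0\le i\le k-1$, the interval $J$ is the union of at most $g^{k-1-i}$ consecutive intervals on which $Z_{K^i}\le\eps^{-1/2}$. We have just proved this for $i=0$. If it holds for some $i<k-1$, then (i) gives $Z_{K^{i+1}}\le C$ on each of these intervals. We group them $g$ at a time. By subadditivity, $Z_{K^{i+1}}\le Cg\le\eps^{-1/2}$ on each group, which proves the claim for $i+1$.

\underline{Step 4: conclusion.} For $i=k-1$, the claim reads $Z_{\Lambda/K}(J)\le\eps^{-1/2}$. By (i), we get $Z_\Lambda(J)\le C$. By (iii) and \eqref{init}, we get
\[
E(u_{\le N}(t))\ls\eps^{1/2}E_N\qquad\text{for }N\ge\Lambda,\ t\in J.
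\]
For $1\le N<\Lambda$, we have $u_{\le N}=P_{\le N}u_{\le\Lambda}$, so $E(u_{\le N})\ls E(u_{\le\Lambda})\ls\eps^{1/2}\Lambda^2E_N$. This improves \eqref{boot}, which therefore holds for every $T$.

It remains to estimate the $L^q$-norm; note that $q\ge p+1$. By Step 2 and \eqref{bern}, we have $\|u_{\le K\Lambda}\|_{L^q(J)}^q\ls_k\eps^{-B}$. For $N>K\Lambda$, (iv) and \eqref{bern} give
\[
\|u_N\|_{L^q(J)}^q\ls\big(\eps_NN^{\frac2{p-1}}\big)^{q-p-1}\eps_N^{p-1}m_N^2=\eps_N^q .
\]
The $\eps_N$ are summable because $s>s_c$. Thus $\|u\|_{L^q(J)}\ls_k\eps^{-B/q}$, uniformly in $T$. Negative times follow by time reversal.
\end{proof}

\section{Source terms and the interaction estimate}\label{s5}

From now on, \eqref{H} holds on $J$.

\subsection{The source terms}
We write $P_N=\sum_{i=1}^dP_N^{(i)}$, where $P_N^{(i)}$ is a smooth multiplier at scale $N$, supported where $N/2\le|\xi|\le2N$ and $|\xi_i|\ge N/4$. For $d=1$, we have $P_N^{(1)}=P_N$. The \emph{$N$-sources} are the following expressions and their real and imaginary parts:

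-- $\bar wH$, $N^{-1}\bar H\nabla w$ and $N^{-1}\bar w\nabla H$, where $(w,H)=(Pu,PF(u))$ and $P\in\{P_N,P_N^{(i)}\}$. These are the terms of $S^\rho$ and $N^{-1}S^j$.

-- $N^{-2}\Pi_NS^e$, where $S^e$ is given by \eqref{energy} with $v=u_{\le N}$ and $R=P_{\le N}F(u)-F(v)$.

-- When $d=1$, the expression $\p_tB_N$, in which $\p_tu$ is replaced by $i\p_x^2u-iF(u)$, and
\begin{equation}\label{B}
B_N:=\Pi_N\Re\Big(\overline{P_N^2|D|^{-2}u}\ F(u_{\le4N})\Big).
\end{equation}

Each $N$-source has the form $S=S'+S''$, where $S'$ is $(p+1)$-linear and $S''$ is $2p$-linear in $(u,\bar u)$. Both $S'$ and $N^2S''$ are integrals of products of translates of their inputs, against measures of total variation $O(1)$. In each term, the only inputs which may have frequency larger than $8N$ are the $p$ inputs of a single occurrence of $F(u)$.

Let $|\zeta_{(1)}|\ge|\zeta_{(2)}|$ be the two largest input frequencies. We claim that, on the support of the symbols,
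\begin{equation}\label{two}
|\zeta_{(1)}|\ge\frac N{2p},\qquad|\zeta_{(2)}|\ge\frac{|\zeta_{(1)}|}{8p}.
\end{equation}
Indeed, the symbol of $R$ vanishes when its inputs all have frequency at most $N/p$, and the other sources contain a factor $P_N$ or $P_N^{(i)}$. This gives the first inequality. When $\Pi_N$ is present, the total frequency is at most $N/(4p)$, and the second inequality follows. In the first family, $w$ and $H$ both have frequency in $[N/2,2N]$. If $|\zeta_{(1)}|\le4N$, each of them has an input of frequency at least $N/(2p)$. Otherwise $\zeta_{(1)}$ is an input of $H$, and the other inputs of $H$ add up to a frequency of size at least $|\zeta_{(1)}|/2$.

We decompose all the inputs dyadically and single out the two largest dyadic frequencies $M\ge M'$. By \eqref{two},
\begin{equation}\label{dec}
S=\sum_{M\ge M'\ge\max(M,N)/C_0}\big(S'_{M,M'}+S''_{M,M'}\big).
\end{equation}
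Here $S'_{M,M'}$ and $S''_{M,M'}$ are sums of $O(1)$ terms with one input $u_M$, one input $u_{M'}$, and all other inputs equal to $u_{\le M'}$ or $u_{\le M'/2}$. The terms with $M\le M_0$ add up to $S$ evaluated at $u_{\le M_0}$. We will also use the following fact:
\begin{equation}\label{pfac}
\text{in $S''_{M,M'}$, at least $p$ of the other factors are averages of $u_{\le32N}$.}
\end{equation}
This is clear if $M'\le16N$. If $M'>16N$, the inputs $u_M$ and $u_{M'}$ both belong to $F(u)$, and we take the $p$ factors outside $F(u)$.

\subsection{A wave against the energy density}
Let $a_\kappa(z):=\int_{-\infty}^z\omega_\kappa$.

\begin{lem}\label{onepass}
Let $\kappa\ge1$ and $N\ge L\kappa$. Let $w$ be a translate of $P_N^{(1)}u$, with momentum density $j$ and source $S^j$. Let $S^e$ be the source of $e_\kappa$. Define
\[
\phi_1(t,x):=\frac1{E_\kappa}\int a_\kappa(x_1-y_1)e_\kappa(y)\,dy,\qquad\phi_2(t,y):=\frac1{Nm_N^2}\int a_\kappa(x_1-y_1)j(x)\,dx.
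\]
These functions are $O(1)$. Suppose that
\begin{equation}\label{hyp}
\Big|\int_J\int\phi_1S^j\Big|\ls Nm_N^2,\qquad\Big|\int_J\int\phi_2\,\Pi_\kappa S^e\Big|\ls E_\kappa.
\end{equation}
Then
\[
\int_J\iint\omega_\kappa(x_1-y_1)|w(x)|^2e_\kappa(y)\,dx\,dy\,dt\ls\frac{m_N^2E_\kappa}N .
\]
\end{lem}

\begin{proof}
We apply \eqref{inter} with $a=a_\kappa$, $\alpha=j$ and $\beta=e_\kappa$. The functional is $O(Nm_N^2E_\kappa)$. By the choice of $\omega$, we have $\Pi_\kappa\phi_2=\phi_2$. So \eqref{hyp} shows that the sources also contribute $O(Nm_N^2E_\kappa)$.

Below, $\omega_\kappa$ stands for $\omega_\kappa(x_1-y_1)$. The spectrum of $w$ lies in $\{|\xi_1|\ge N/4\}$. By \eqref{w2}, for each $y_1$,
\begin{equation}\label{low}
N^2\int\omega_\kappa|w|^2dx\ls\int\omega_\kappa|\p_1w|^2dx.
\end{equation}
Next, let $f$ be the flux in \eqref{energy} for $v=u_{\le\kappa}$. By \eqref{bern},
\[
|f|\ls|\nabla v||\Delta v|+\big(\|v\|_{L^\infty}^{\frac{p-1}2}+\theta\big)e_\kappa\ls|\nabla v||\Delta v|+\kappa e_\kappa .
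\]
Using \eqref{w2} again, we get $\int\omega_\kappa|f|\,dy\ls\kappa\int\omega_\kappa e_\kappa\,dy$ for each $x_1$.

Set $\mathcal P:=\iint\omega_\kappa|\p_1w(x)|^2e_\kappa(y)$. We have $|\omega_\kappa''|\ls\kappa^2\omega_\kappa$ and $|j|\le2|w||\p_1w|$. Therefore
\[
\iint\omega_\kappa\big[\sT(x)e_\kappa(y)-j(x)f(y)\big]\ge\Big(4-C\frac{\kappa^2}{N^2}-C\frac\kappa N\Big)\mathcal P\ge\mathcal P,
\]
provided that $L$ is large enough. Hence $\int_J\mathcal P\,dt\ls Nm_N^2E_\kappa$, and \eqref{low} concludes the proof.
\end{proof}

The same lemma holds for $P_N^{(i)}u$, with $x_i$ in place of $x_1$.

\section{The key estimate in dimensions two and three}\label{s6}

\begin{proof}[Proof of Proposition~\ref{key} for $d=2,3$]
By assumption, $Q_M\le\eps^{1/2}m_M^2$ for $M\ge\lambda$. Let $S$ be an $N$-source with $N\ge C_0\lambda$. In $S''_{M,M'}$, we use \eqref{pfac} and \eqref{bern} to bound $p-1$ factors in $L^\infty$, which compensates the coefficient $N^{-2}$. Both terms in \eqref{dec} are then bounded in $L^1(J)$ by integrals of the form
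\[
\int_J\int|u_M||u_{M'}||u_{\le M'}|^{p-1}\ls Q_M^{1/2}Q_{M'}^{1/2}.
\]
Summing over $M$ and $M'$, we obtain
\begin{equation}\label{src23}
\|S\|_{L^1(J)}\ls\eps^{1/2}\sum_{M\ge N/C_0}m_M^2\ls\eps^{1/2}m_N^2\qquad(N\ge C_0\lambda).
\end{equation}

With $\theta=0$, we have $\frac d{dt}E(u_{\le N})=\int\Pi_NS^e\,dx$. So \eqref{src23} gives (iii). Lemma~\ref{mor}, applied to $w=u_N$ with $\mu=0$, gives (iv) for all $N\ge C_0\lambda$.

Let us prove (i). Take $N\ge K\lambda$, and set $\kappa:=N/L\ge C_0\lambda$ and $v:=u_{\le\kappa}$. By (iv) and H\"older's inequality,
\begin{equation}\label{bal}
\int_J\int|u_N|^2|u_M|^{p-1}\ls\eps^{p-1}m_N^2\qquad(\kappa<M\le N).
\end{equation}
It remains to estimate $\int_J\int|u_N|^2|v|^{p-1}$. We claim that
\begin{equation}\label{plane}
|v(x)|^{p-1}\ls\frac{\eps\kappa}{E_\kappa}\int\omega_\kappa(x_1-y_1)e_\kappa(y)\,dy.
\end{equation}

\underline{Case $d=2$.} The fundamental theorem of calculus in $y'$ gives
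\[
\sup_{y'}|v(y_1,y')|^{\frac{p+3}2}\ls\int|v|^{\frac{p+1}2}|\p_2v|\,dy'\ls\int e_\kappa(y_1,y')\,dy'.
\]
We combine this with \eqref{w1}. The remaining power of $v$ satisfies $\|v\|_{L^\infty}^{\frac{p-5}2}\ls\kappa^{\frac{p-5}{p-1}}$. Since $E_\kappa\le\eps^2\kappa^{\frac4{p-1}}$, we obtain \eqref{plane}.

\underline{Case $d=3$.} The Cauchy--Schwarz inequality in the Fourier variable $\xi'\in\R^2$ gives
\[
\sup_{y'}|v(y_1,y')|^2\ls\int_{|\xi'|\le2\kappa}\frac{d\xi'}{|\xi'|^2+\theta^2}\int e_\kappa(y_1,y')\,dy'\ls\log\Big(\frac\kappa\theta\Big)\int e_\kappa(y_1,y')\,dy'.
\]
Since $s>\frac12$ and $\theta^2=\eps^{A+2}$, we have
\[
\frac{E_\kappa}\kappa\log\frac\kappa\theta=\eps^2\kappa^{1-2s}\log\frac\kappa\theta\ls\eps.
\]
Together with \eqref{w1}, this proves \eqref{plane}.

The assumption \eqref{hyp} follows from \eqref{src23} at the scales $N$ and $\kappa$. By \eqref{plane} and Lemma~\ref{onepass},
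\[
\int_J\int|P_N^{(1)}u|^2|v|^{p-1}\ls\frac{\eps\kappa}{E_\kappa}\cdot\frac{m_N^2E_\kappa}N\le\eps m_N^2,
\]
and similarly in the other directions. With \eqref{bal}, we get $Q_N\ls\eps m_N^2$, which is (i).

Finally, under the assumption of (ii), H\"older's inequality gives $Q_N\ls\eps^4\ls\eps m_N^2$ for $1\le N<K$. The frequencies $N\ge K$ are covered by (i).
\end{proof}

\section{The key estimate in dimension one}\label{s7}

In this section $d=1$, so that $p\ge7$ and $2s_c=\frac{p-5}{p-1}$. We set $\Theta:=\eps^{-1/2}$ and assume that $Z_\lambda(J)\le\Theta$. The last bound in \eqref{bern} gives $\|u_{\le N}\|_{L^\infty}^{p-1}\ls\eps^{3/2}N^2$.

\subsection{Space-time estimates}
For two functions $w,z$, with mass and momentum densities $\rho_w,j_w$ and $\rho_z,j_z$, we have
\begin{align}
|\p_x(w\bar z)|^2&=|\p_xw|^2\rho_z+\rho_w|\p_xz|^2+\tfrac12(\p_x\rho_w\,\p_x\rho_z-j_wj_z),\label{id1}\\
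|z\p_xw-w\p_xz|^2&=|\p_x(w\bar z)|^2-\p_x\rho_w\,\p_x\rho_z.\label{id2}
\end{align}

\begin{lem}\label{st}
Let $M\ge L\lambda$. Then
\begin{align}
\int_J\int|u_M|^2|\p_xu_{\le\kappa}|^2&\ls\Theta\,m_M^2E_\kappa/M&&(\lambda\le\kappa\le M/8),\label{G1}\\
\int_J\int|u_M|^2|u_{\le\kappa}|^{p+1}&\ls\Theta\,m_M^2E_\kappa/M&&(\lambda\le\kappa\ls M),\label{G2}\\
\int_J\int|u_M|^2|u_{\le\kappa}|^{2p-4}&\ls\Theta\,\eps^2m_M^2M^{1+2s_c}&&(\lambda\le\kappa\ls M).\label{G3}
\end{align}
Moreover, if $N\ge K\lambda$, $N/C_0\le M\le C_1N$ and $N'\ge\lambda$, then
\begin{equation}\label{G4}
\int_J\int|u_{N'}|^2|u_M|^2|u_{\le C_1N}|^{p-1}\ls\eps\,\frac{N^2}{N+N'}\,m_N^2m_{N'}^2.
\end{equation}
\end{lem}

\begin{proof}
If $\lambda\le M_2\le M_1/8$, the spectrum of $u_{M_1}\overline{u_{M_2}^h}$ lies in $\{|\xi|\ge M_1/4\}$. The definition of $Z_\lambda$ gives
\begin{equation}\label{tr}
\int_J\int|u_{M_1}|^2|u_{M_2}|^2\ls\Theta\,m_{M_1}^2m_{M_2}^2/M_1.
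\end{equation}
For $M_1\ge\lambda$ and $r\ge8$, the inequality \eqref{GN} and Bernstein's inequality give
\begin{equation}\label{Lr}
\|u_{M_1}\|_{L^r(J)}^r\ls Z_\lambda(J)\,M_1m_{M_1}^8\big(M_1^{1/2}m_{M_1}\big)^{r-8}.
\end{equation}
We deduce that
\begin{equation}\label{dy}
\int_J\int|u_M|^2|u_{M_2}|^{p+1}\ls\Theta\,\eps^{p-1}m_M^2E_{M_2}/M\qquad(\lambda\le M_2\ls M).
\end{equation}
Indeed, for $M_2\le M/8$ we use \eqref{tr} and $\|u_{M_2}\|_{L^\infty}^{p-1}\ls\eps^{p-1}M_2^2$. For $M_2\sim M$ we use H\"older's inequality and \eqref{Lr} with $r=p+3$.

Now we write $u_{\le\kappa}=u_{\le\lambda}+\sum_{\lambda<M_2\le\kappa}u_{M_2}$ and apply the triangle inequality for the measure $|u_M|^2dx\,dt$. The term $u_{\le\lambda}$ is controlled by $Z_\lambda$, and the others by \eqref{tr} or \eqref{dy}. Since $s<1$, the sequence $E_{M_2}$ grows geometrically. This proves \eqref{G1} and \eqref{G2}.

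The bound \eqref{G3} follows from \eqref{G2}, from $\|u_{\le\kappa}\|_{L^\infty}^{p-5}\ls M^{4s_c}$, and from $E_M\le\eps^2M^{2-2s_c}$.

We turn to \eqref{G4}. If $N'/M\notin[\frac14,4]$, we use \eqref{tr} and $\|u_{\le C_1N}\|_{L^\infty}^{p-1}\ls\eps^{3/2}N^2$. Otherwise $N'\sim M\sim N$. Then H\"older's inequality for the measure $|u_M|^2dx\,dt$, with \eqref{dy} and \eqref{G2}, bounds the integral by
\[
\Theta\,\eps^{2\frac{p-1}{p+1}}m_N^2E_N/N\le\eps Nm_N^4.\qedhere
\]
\end{proof}

\subsection{Cancellations in the source terms}
We now consider the three sources
\begin{equation}\label{three}
S^\rho+\p_tB_N,\qquad N^{-1}S^j,\qquad N^{-2}\Pi_NS^e,
\end{equation}
where $w=u_N$ and $v=u_{\le N}$. The first one is the source of the \emph{corrected mass density} $|u_N|^2+B_N$, whose flux is still $j$.

Let $2n:=p+1$, $\iota_j:=(-1)^{j-1}$, and
\[
\sigma(\zeta):=\sum_{j=1}^{2n}\iota_j\zeta_j,\qquad\Omega(\zeta):=\sum_{j=1}^{2n}\iota_j\zeta_j^2 .
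\]
We normalize the Fourier transform by $f(x)=\int e^{ix\zeta}\widehat f(\zeta)\,d\zeta$. The $(p+1)$-linear part of each source in \eqref{three} can be written
\[
S'=\int e^{ix\sigma(\zeta)}\,b(\zeta/N)\,\widehat u(\zeta_1)\overline{\widehat u(\zeta_2)}\cdots\overline{\widehat u(\zeta_{2n})}\,d\zeta .
\]
The symbol $b$ is smooth and does not depend on $N$. We symmetrize it over the odd indices and over the even indices.

\begin{lem}\label{cancel}
For each source in \eqref{three}, the symbol $b$ vanishes at the points of $\{\sigma=0\}$ such that
\begin{enumerate}
\item[(I)] all the nonzero coordinates are equal, or
\item[(II)] at most two coordinates are nonzero.
\end{enumerate}
\end{lem}

\begin{proof}
On $\{\sigma=0\}$, the three symbols are $i/n$ times, respectively,
\begin{gather*}
\sum_j\iota_j\psi^2(\zeta_j)-\frac{\Omega(\zeta)}2\sum_j\frac{\psi^2(\zeta_j)}{\zeta_j^2}\prod_{l\ne j}\chi(\zeta_l/4),\\
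2\sum_j\iota_j\zeta_j\psi^2(\zeta_j),\qquad\qquad\sum_j\iota_j\zeta_j^2\Big(\chi^2(\zeta_j)-\prod_l\chi(\zeta_l)\Big).
\end{gather*}
In case (I), the condition $\sigma=0$ forces as many odd as even indices among the nonzero coordinates. Then $\Omega$ and all the alternating sums vanish.

The only situation in (II) which is not covered by (I) is that of two coordinates $\xi$ and $-\xi$, whose indices have the same parity. The first symbol is then $\pm\big(2\psi^2(\xi)-\xi^2\cdot2\psi^2(\xi)\xi^{-2}\big)=0$, because $\chi(\xi/4)=1$ on the support of $\psi$. The second one vanishes because $\xi\psi^2(\xi)$ is odd. In the third one, $\prod_l\chi(\zeta_l)=\chi^2(\xi)$, so each term is zero.
\end{proof}

\subsection{Estimates of the source terms}
\begin{defn}
A weight $\phi(t,x)$ is \emph{$N$-admissible} if $|\phi|\ls1$ and, for $N/C_0\le M\le C_1N$,
\[
\int_J\int|\p_x\phi|\,|u_M|^2|u_{\le C_1N}|^{p-1}\ls\eps Nm_N^2 .
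\]
\end{defn}

\begin{lem}\label{src1}
-- Let $N\ge K\lambda$, let $S$ be one of the sources \eqref{three}, and let $\phi$ be $N$-admissible. Then
\[
\Big|\int_J\int\phi S\Big|\ls\eps m_N^2 .
\]
-- Under the assumptions of Proposition~\ref{key}(ii), every $N$-source with $1\le N<K$ satisfies $\|S\|_{L^1(J)}\ls m_N^2$.
\end{lem}

\begin{proof}
\underline{Step 1: the terms which need no cancellation.} Let $N\ge\lambda$ and $M'\ge L\lambda$ in \eqref{dec}. Suppose that $M>C_1N$. Then $M'>64N$, so in $S'_{M,M'}$ the inputs $u_M$ and $u_{M'}$ belong to $F(u)$. The factor outside $F(u)$ is an average of $N^{-1}\p_xu_{\le4N}$. By \eqref{G1}, \eqref{G3} and the Cauchy--Schwarz inequality,
\begin{equation}\label{hi}
\|S'_{M,M'}\|_{L^1(J)}\ls\frac1N\Big(\frac{\Theta m_M^2E_N}M\Big)^{\frac12}\big(\Theta\eps^2m_M^2M^{1+2s_c}\big)^{\frac12}\ls\eps m_M^2\Big(\frac MN\Big)^{s_c}.
\end{equation}
The same bound holds for $S''_{M,M'}$, without the restriction $M>C_1N$. To see this, consider the $p$ factors in \eqref{pfac}. We bound $\frac{p-1}2$ of them in $L^\infty$, which gives $O(N)$, and we pair the other $\frac{p+1}2$ with $u_M$, using \eqref{G2} instead of \eqref{G1}. Since $2s>s_c$, the right side of \eqref{hi} sums over $M\ge N/C_0$ to $O(\eps m_N^2)$.

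This proves the second statement. Indeed, the terms with $M>K^2$ are covered by \eqref{hi}. The other terms add up to $S$ evaluated at $u_{\le K^2}$, which is $O(\eps^4)$ in $L^1(J)$ by H\"older's inequality and \eqref{bern}.

\underline{Step 2: division of the symbol.} For the first statement, it remains to treat $S'$ evaluated at $u_{\le C_1N}$. Let $\kappa:=N/(8C_0)\ge L\lambda$. We split each input as
\[
u_{\le C_1N}=u_{\le\kappa}+\sum_{\kappa<M\le C_1N}u_M .
\]
This produces $O(1)$ terms. In a given term, let $\mathcal H$ be the set of indices $j$ whose input is a dyadic piece $u_{M_j}$. By \eqref{two}, the term vanishes unless there are two indices $j_1,j_2\in\mathcal H$ with $M_{j_1},M_{j_2}\ge N/C_0=8\kappa$. We consider the linear forms
\[
\sigma,\qquad\zeta_j\ \ (j\notin\mathcal H),\qquad\text{and, only if }|\mathcal H|\ge3,\quad\zeta_j-\zeta_l\ \ (j,l\in\mathcal H).
\]
By Lemma~\ref{cancel}, $b$ vanishes on their common kernel: we use (II) if $|\mathcal H|=2$ and (I) otherwise. Taylor's formula gives $b=\sum_gg\,b_g$, where $g$ runs over these forms and $b_g$ is smooth.

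The inputs have frequency at most $2C_1N$, so we may cut off $b_g$ to a fixed compact set. Its inverse Fourier transform is then integrable, and its only effect is to average over translations of the inputs. We are left with the three types of symbols $g(\zeta)/N$.

\underline{Step 3: the three types.}

-- If $g=\sigma$, we integrate by parts and the derivative falls on $\phi$. We apply the Cauchy--Schwarz inequality to the inputs $j_1$ and $j_2$. By admissibility, the contribution is $O(\eps m_N^2)$.

-- If $g=\zeta_j$ with $j\notin\mathcal H$, the $j$-th input becomes $N^{-1}\p_xu_{\le\kappa}$. We pair it with $u_{M_{j_1}}$ and use \eqref{G1}. The other factors are $u_{M_{j_2}}$ and $p-2$ averages of $u_{\le C_1N}$, and we use \eqref{G3}. The contribution is bounded by \eqref{hi} with $M=N$, so it is $O(\eps m_N^2)$.

-- If $g=\zeta_j-\zeta_l$, let $w,z$ be the corresponding translates of $u_{M_j},u_{M_l}$. Up to a sign and a conjugation, their product is replaced by $iN^{-1}\p_x(w\bar z)$ if $j$ and $l$ have opposite parities, and by $iN^{-1}(z\p_xw-w\p_xz)$ otherwise. By the definition of $Z_\lambda$ and \eqref{id2}, both expressions have squared $L^2(J)$-norm
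\[
\ls N^{-2}\,\Theta Nm_N^4=N^{-2}\,\Theta m_N^2E_N/N .
\]
Since $|\mathcal H|\ge3$, one of the other inputs is a dyadic piece of frequency $\sim N$. So \eqref{G3} applies to the other factors, and the contribution is again $O(\eps m_N^2)$.
\end{proof}

\subsection{Proof of the key estimate}
\begin{proof}[Proof of Proposition~\ref{key} for $d=1$]
Statement (iii) is Lemma~\ref{src1} with $\phi=1$. Statement (iv) follows from (i) and from \eqref{Lr} at the level $K\lambda$, with $r=p+1$.

We prove (i) and (ii) together. Let $\lambda':=K\lambda$ in case (i), and $\lambda':=\lambda=1$ in case (ii). We must show that $Z_{\lambda'}(J)\ls1$. Sources at scales $\lambda'\le N<K\lambda$ occur only in case (ii), and the second part of Lemma~\ref{src1} controls them against any bounded weight. For sources at scales $N\ge K\lambda$, we have to check admissibility.

\underline{Step 1: two kinds of admissible weights.} Let $N\ge K\lambda$ and $|\phi|\ls1$. By \eqref{G4}, the weight $\phi$ is $N$-admissible if
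\begin{equation}\label{kind1}
\text{$|\p_x\phi|$ is bounded by $O(1)$ averages of functions $m_{N'}^{-2}|u_{N'}|^2$, with $N'\ge\lambda$.}
\end{equation}
It is also $N$-admissible if
\begin{equation}\label{kind2}
\text{$|\p_x\phi|$ is bounded by an average of $E_\kappa^{-1}e_\kappa$, with $\lambda\le\kappa\le N/L$.}
\end{equation}
Indeed, in this case $M\ge N/C_0\ge8\kappa$. By \eqref{G1} and \eqref{G2}, the integral in the definition of admissibility is $\ls\eps^{3/2}N^2\cdot\Theta m_N^2/N=\eps Nm_N^2$.

\underline{Step 2: the second term of $Z_{\lambda'}$.} Let $\kappa=\lambda'$ and $N\ge L\kappa$. In Lemma~\ref{onepass}, the weight $\phi_1$ satisfies \eqref{kind2} and the weight $\phi_2$ satisfies \eqref{kind1}. So \eqref{hyp} follows from Lemma~\ref{src1}. By \eqref{w1}, we have $e_\kappa\ls\omega_\kappa*e_\kappa$. Hence Lemma~\ref{onepass} gives
\[
\int_J\int|u_N|^2e_\kappa\ls m_N^2E_\kappa/N .
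\]

\underline{Step 3: the first term of $Z_{\lambda'}$.} Let $\widetilde B_N:=B_N$ if $N\ge K\lambda$, and $\widetilde B_N:=0$ otherwise. From \eqref{B}, \eqref{H} and \eqref{bern},
\[
\|B_N\|_{L^1}\ls N^{-2}m_N\|u_{\le4N}\|_{L^\infty}^{\frac{p-1}2}\|u_{\le4N}\|_{L^{p+1}}^{\frac{p+1}2}\ls m_N^2 .
\]
The symbol of $B_N$ satisfies \eqref{two}. Therefore $|B_N|$ is bounded by $O(1)$ averages, over independent translations of the two factors, of
\begin{equation}\label{Bpt}
N^{-2}|u_M|^2|u_{\le C_1N}|^{p-1},\qquad N/C_0\le M\le C_1N.
\end{equation}
By \eqref{bern}, it is also bounded by $O(1)$ averages of the functions $|u_M|^2$.

Let $N,N'\ge\lambda'$, $w:=u_N$ and $z:=u_{N'}^h$. We set $\widetilde\rho_w:=\rho_w+\widetilde B_N$, $\widetilde\rho_z:=\rho_z+\widetilde B_{N'}^h$, and
\[
\mathcal I(t):=\iint_{x>y}\big[j_w(x)\widetilde\rho_z(y)-\widetilde\rho_w(x)j_z(y)\big]\,dx\,dy.
\]
Then $|\mathcal I|\ls(N+N')m_N^2m_{N'}^2$. By \eqref{inter}, \eqref{id1} and an integration by parts,
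\[
\frac{d\mathcal I}{dt}=4\|\p_x(w\bar z)\|_{L^2}^2+\int\big(\sT_w\widetilde B_{N'}^h+\widetilde B_N\sT_z\big)\,dx+(\text{four source terms}).
\]
The stresses $|\sT_w|$ and $|\sT_z|$ are bounded by averages of $N^2|u_N|^2$ and $N'^2|u_{N'}|^2$. So \eqref{Bpt} and \eqref{G4} show that the time integral of the second term is $O\big(\eps(N+N')m_N^2m_{N'}^2\big)$.

In the source terms, the sources of $j_w$ and $\widetilde\rho_w$ are tested against primitives of $\widetilde\rho_z$ and $j_z$, and symmetrically. After division by $m_{N'}^2$ and $N'm_{N'}^2$ respectively, these primitives are $O(1)$ and satisfy \eqref{kind1}. By Lemma~\ref{src1}, the time integral of the source terms is $O\big((N+N')m_N^2m_{N'}^2\big)$. We conclude that
\[
\|\p_x(u_N\overline{u_{N'}^h})\|_{L^2(J)}^2\ls(N+N')m_N^2m_{N'}^2 .
\]
Together with Step 2, this gives $Z_{\lambda'}(J)\ls1$.
\end{proof}

\appendix
\section{Construction of the global flow and scattering}\label{app}

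Let $r:=\frac{2(d+2)}d$, and let $r'$ be its conjugate exponent. We use the following classical facts; see \cite{CW,Caz,Tao}.

\begin{prop}\label{loc}
Let $(d,p)$ be as in \eqref{cases} and $s>s_c$.

-- For every $R_0>0$, there exists $T>0$ such that each datum with $\|u_0\|_{H^s}\le R_0$ generates a solution $u\in C([-T,T];H^s)$. It is unique among the solutions for which $\langle\nabla\rangle^su$ belongs to the admissible Strichartz spaces, and it depends continuously on $u_0$ in these spaces.

-- If $u_0\in H^k$ for every $k$, the solution is global and smooth.

-- For every interval $J$ and $t_0\in J$,
\[
\|\langle\nabla\rangle^su\|_{L^\infty(J;L^2)\cap L^r(J)}\ls\|u(t_0)\|_{H^s}+\|\langle\nabla\rangle^sF(u)\|_{L^{r'}(J)},
\]
\[
\|\langle\nabla\rangle^sF(u)\|_{L^{r'}(J)}\ls\|u\|_{L^q(J)}^{p-1}\|\langle\nabla\rangle^su\|_{L^r(J)}.
\]
\end{prop}

\begin{proof}[Proof of Theorem~\ref{main}]
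Fix $s'\in(s_c,1)$ with $s'\le s$. If $u$ is smooth, Proposition~\ref{apriori} applied with $s'$ gives the stated bound in $L^q$. We split $\R$ into finitely many intervals on which the $L^q$-norm is a small constant. Their number is bounded in terms of $\|u_0\|_{H^s}$. The last two inequalities of Proposition~\ref{loc} then give
\begin{equation}\label{fin}
\|\langle\nabla\rangle^su\|_{L^\infty(\R;L^2)\cap L^r(\R\times\R^d)}\le C(\|u_0\|_{H^s}).
\end{equation}

Now let $u_0\in H^s$, and approximate it in $H^s$ by the data $P_{\le N}u_0$. By \eqref{fin}, the corresponding smooth solutions are bounded in $L^\infty(\R;H^s)$, uniformly in $N$. We can therefore iterate the local theory with a fixed time step. It shows that they converge, locally uniformly in time, to a global solution $u$ with datum $u_0$. The bound in $L^q$ and \eqref{fin} pass to the limit.

In particular $\langle\nabla\rangle^sF(u)\in L^{r'}(\R\times\R^d)$. By the dual Strichartz estimate, the integrals
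\[
u_\pm:=u_0-i\int_0^{\pm\infty}e^{-it\Delta}F(u(t))\,dt
\]
converge in $H^s$. Duhamel's formula then gives $\|u(t)-e^{it\Delta}u_\pm\|_{H^s}\to0$ as $t\to\pm\infty$.
\end{proof}

\end{document}
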